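\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Stability conditions with coefficients]{Stability conditions on Fukaya categories of punctured surfaces with coefficients}
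\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quadratic differential of finite area defines a stability condition on the wrapped Fukaya category of a punctured Riemann surface. We show that it has a unique product with every stability condition on every dg category. This proves the existence part of the conjecture of Kontsevich and Haiden--Katzarkov--Simpson for constant coefficients on a compact flat surface. As an application, we obtain stability conditions given by periods on the wrapped Fukaya categories of products of punctured surfaces, in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{CHL}, Cho, Hong and Lau built the mirror of a punctured Riemann surface, together with a functor realizing homological mirror symmetry, from finitely many immersed Lagrangians. These Lagrangians are read off from a pair-of-pants decomposition. For the four-punctured sphere they found that a different decomposition gives the flopped mirror, and they asked how such choices relate to the stability conditions of Haiden--Katzarkov--Kontsevich \cite{HKK}.

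Behind this question lies a general expectation \cite{TY,Joy}. A holomorphic volume form should define a stability condition on the Fukaya category, with special Lagrangians as semistable objects, and should thereby select the objects from which a mirror is built. For surfaces the stability condition is constructed in \cite{HKK}. In higher dimensions its existence is open in general.

Kontsevich proposed to reach higher dimensions through Fukaya categories of surfaces with coefficients in another category. Haiden--Katzarkov--Simpson \cite{HKS} conjecture that a holomorphic family of stability conditions on the coefficients integrates to a stability condition whose semistable objects are spectral networks; see also \cite{HKKP}. When the coefficients are constant and the surface is flat, the category is a tensor product, and the conjecture predicts a product in the following sense.

\begin{defn}\label{def:prod}
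Let $\sigma_\cD=(Z_\cD,P_\cD)$ and $\sigma_\cC=(Z_\cC,P_\cC)$ be stability conditions on dg categories $\cD$ and $\cC$, with respect to lattices $\Gamma_\cD$ and $\Gamma_\cC$. A \emph{product} of them is a stability condition $(Z,Q)$ on $\cD\otimes\cC$, with the support property for $\Gamma_\cD\otimes\Gamma_\cC$, such that $\cl(M\boxtimes A)=\cl(M)\otimes\cl(A)$,
\[
Z=Z_\cD\otimes Z_\cC,\qquad\text{and}\qquad P_\cD(\psi)\boxtimes P_\cC(\phi)\subset Q(\psi+\phi)\quad\text{for all }\psi,\phi\in\R .
\]
\end{defn}

Let $\Sigma$ be a compact connected Riemann surface with a non-empty finite set removed. Let $\xi$ be a holomorphic quadratic differential on $\Sigma$ without zeros and of finite area, so that it has at most simple poles at the punctures. We write $S$ for the resulting compact flat surface, $\cF(S)$ for the wrapped Fukaya category of $\Sigma$ graded by $\xi$, and $\sigma_S$ for the stability condition of \cite{HKK}.

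\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $\cC$ be any dg category with a stability condition $\sigma_\cC$. Then $\sigma_S$ and $\sigma_\cC$ have a unique product on $\cF(S)\otimes\cC$.
\end{thm}

Since $\cC$ is arbitrary, the theorem can be iterated.

\begin{cor}\label{cor:intro}
Let $(\Sigma_1,\xi_1),\dots,(\Sigma_n,\xi_n)$ be as above. The split-closed derived wrapped Fukaya category of $\Sigma_1\times\dots\times\Sigma_n$ has a stability condition with central charge
\[
Z(L)=\int_L\sqrt{\xi_1}\wedge\dots\wedge\sqrt{\xi_n}
\]
on products $L$ of graded curves, whose classes generate the Grothendieck group. Every product of saddle connections and closed geodesics is semistable, and its phase is the sum of the phases of the factors.
\end{cor}

As far as we know, this is new already for two surfaces of genus at least two.

Several constructions of products are known. The conjecture is verified in \cite{HKS} for certain marked discs with coefficients in the $A_2$ quiver. Liu \cite{Liu}, building on Abramovich--Polishchuk \cite{AP}, multiplied a stability condition on a smooth projective variety with a smooth projective curve. This was developed further in \cite{LMPSZ,Li2}. Special Lagrangians in product situations are studied in \cite{Fan}, and related recent constructions for matrix factorizations and Kuznetsov components appear in \cite{ALT,Wu}.

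Our setting differs from these in two ways. First, nothing is assumed about the coefficients: $\cC$ need not be smooth or proper, and $\sigma_\cC$ need not be rational. Second, $S$ has finite area. Then the morphism spaces of $\cF(S)$ have infinite total dimension, the phases of stable objects are dense \cite{Mas}, and no heart of $\sigma_S$ has finite length \cite[\S1.3]{HKK}. So there is no quiver heart from which to begin.

Here is an outline of the proof. We first construct products when the first factor has finite hearts in a dense set of directions (Theorem \ref{thm:finite}). This applies to flat surfaces of infinite area. It is a preparatory step, close in spirit to Liu's argument, and the main work lies in passing from it to finite area.

For this we enlarge one cylinder of $S$ by $\eps$, which opens two holes of size $\eps$, and we attach infinite ends to the holes. The Fukaya category of the new surface has $\cF(S)$ as a quotient, with quotient functor $\pi$. Its tensor product with $\cC$ carries a product stability condition $(Z_\eps,Q_\eps)$. We prove two estimates, with $K$ independent of $\eps$:
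\begin{equation}\label{eq:intro}
\|\cl(\pi E)\|\le K|Z_\eps(E)|\ \text{ for semistable }E,\qquad d(Q_\eps,Q_{\eps'})\le K\sqrt\eps\ \text{ for }\eps'\le\eps .
\end{equation}
The first comes from a Schwarz lemma for stability conditions (Proposition \ref{prop:schwarz}), which deduces the support property from a bound on phases over a holomorphic disc. The second comes from a quadratic inequality attached to the cylinder (Proposition \ref{prop:cauchy}). Finally, by rotating the holes through more than a half turn, we show that the objects whose mass tends to zero are exactly those killed by $\pi$. The limit $\eps\to0$ then descends to the quotient.

Passing to the quotient by massless objects is an idea of \cite{Bol,BPPW}; compare also \cite{BMQS}. We carry out the limit directly, since \eqref{eq:intro} does not control the multiplicity of the holes in a stable object. Opening holes by inserting thin parallelograms is a standard device for flat surfaces \cite{MZ}.

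We do not prove the other half of the conjecture in \cite{HKS}, that semistable objects are represented by spectral networks, and we do not treat non-constant coefficients. We use the topological Fukaya category of \cite{HKK}, not the Novikov model of \cite{HKS}.

\subsection*{Notations}
We fix a field $k$. All dg categories are small and pretriangulated, and we use the same letter for their homotopy categories. We write $\cD\otimes\cC$ for the pretriangulated hull of the tensor product, so that
\begin{equation}\label{eq:kunneth}
\Hom^n(M\boxtimes A,M'\boxtimes A')=\bigoplus_{j}\Hom^j(M,M')\otimes\Hom^{n-j}(A,A').
\end{equation}
Angle brackets denote extension closure. The letter $K$ denotes positive constants, which may change from line to line.

\section{Stability conditions and flat surfaces}

In this section we recall the results of \cite{Bri} and \cite{HKK} that we use. Three general lemmas on stability conditions are proved in Appendix \ref{app}.

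\subsection{Stability conditions}
A stability condition $\sigma=(Z,P)$ is always taken with respect to a homomorphism $\cl:K_0\to\Gamma$ to a finitely generated abelian group. It is required to have the \emph{support property}: $\|\cl(E)\|\le K|Z(E)|$ for semistable $E$, for a norm on $\Gamma\otimes\R$. We write $\phi^\pm(E)$ for the extreme phases of the Harder--Narasimhan (HN) factors $E_i$ of $E$, and $m(E)=\sum|Z(E_i)|$ for the mass. The distance $d(P,P')$ between slicings is the supremum of the differences of $\phi^+$ and of $\phi^-$ over all non-zero objects.

\begin{thm}[{\cite[Theorem 7.1]{Bri}, \cite[Appendix A]{BMS}}]\label{thm:def}
Let $0<\delta<1/8$, and let $Z':\Gamma\to\C$ satisfy $|Z'(E)-Z(E)|<\sin(\pi\delta)|Z(E)|$ for all $\sigma$-semistable $E$. Then there is a unique stability condition $(Z',P')$ with $d(P,P')<\delta$. It depends continuously on $Z'$.
\end{thm}

The map $\sigma\mapsto Z$ is a local homeomorphism from a Hausdorff space. Hence a connected continuous family through $\sigma$, with central charges in this range, consists of the stability conditions given by the theorem.

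\subsection{Flat surfaces}
Let $X$ be a connected flat surface of finite type in the sense of \cite{HKK}, with at least one singular point. Cone angles lie in $\pi\Z_{>0}\cup\{\infty\}$, and marked points of angle $2\pi$ count as singular. The category $\cF(X)$ depends only on the underlying graded marked surface. We use the following facts.

\begin{enumerate}
\item[(F1)] \cite[\S\S4--5]{HKK} The indecomposable objects of $\cF(X)$ are graded curves with local systems. The group $\Gamma_X=K_0(\cF(X))$ is the first homology of $X$ relative to the singular points, twisted by the orientations of the horizontal foliation. The flat structure defines a stability condition $\sigma_X$ whose central charge is the period map. Its stable objects are the graded saddle connections, which have endomorphism ring $k$, and the closed geodesics with irreducible local systems. The HN phases of a curve are the phases of the straight pieces of its geodesic representative.
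\item[(F2)] \cite[\S5]{HKK} The map from marked flat structures to stability conditions is continuous, and its image is a union of connected components.
\item[(F3)] \cite[\S2.4, \S6]{HKK} Suppose that $X$ has infinite area and no saddle connection of phase $\psi$. The singular leaves of phase $\psi$ cut $X$ into half-planes and finitely many strips. The heart $P_X((\psi,\psi+1])$ has finite length, and its simple objects are the saddle connections crossing the strips, one for each strip. The dual basis of $\Hom(\Gamma_X,\Z)$ is given by intersection numbers with a leaf in each strip.
\item[(F4)] \cite[\S3.5]{HKK} Adding a boundary arc to the marked boundary replaces the Fukaya category by its dg quotient by that arc. The quotient functor sends a curve to the same curve, or to zero if the curve can now be pushed into the marked boundary.
\end{enumerate}

\begin{lemma}\label{lem:transverse}
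Suppose that the phase function of a graded curve $\gamma$ in $S$ takes values in a closed interval $I$ of length less than $1$. Then $\gamma$, with any local system, lies in $P_S(I)$.
\end{lemma}

\begin{proof}
Choose $\psi$ with $I\subset(\psi,\psi+1)$ which is not the phase of a saddle connection. Lift $\gamma$ and its geodesic representative to the completed universal cover of the smooth part of $S$. Each lift meets every non-singular leaf of phase $\psi$ at most once, the first by transversality and the second because it is geodesic. So they meet the same leaves, namely those separating their ends. They do so with the same intersection indices, because they are isotopic. Hence all straight pieces of the geodesic have phases in $(\psi,\psi+1)$. Now vary $\psi$ and use (F1).
\end{proof}

\section{Geometric approach to products}

In this section we describe the picture behind the proof. It serves as motivation only.

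According to \cite{HKS}, a semistable object of phase $t$ should be a graph with straight edges, where an edge of phase $\psi$ is labelled by a semistable object of $\cC$ of phase $t-\psi$. One may think of the central charge of a label as the tension in the edge. Intersecting the graph with a straight line gives an object of $\cC$ whose phases lie in an interval of length one. In other words, the tension across a line has a sign.

In infinite area, the lines in a generic direction escape to infinity in finitely many strips. The resulting finitely many inequalities are enough to construct the product. In finite area a generic line is dense, so we open holes of size $\eps$ through which the lines can escape.

An edge joining the two ends of a hole may then carry a tension of order $1/\eps$ while the total mass stays bounded. This is why the support property is not uniform in $\eps$. However, such an edge is nearly parallel to the hole, so shrinking the hole should hardly change the phase. To measure this we use the lines which run from one hole to the other after winding $n$ times around a cylinder.

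\section{Algebraic approach to products}

In this section we state the product theorem for categories with finite hearts, and prove the two tools which we then apply to it.

\subsection{Glued t-structures}
We call $s_1,\dots,s_r\in\cD$ a \emph{simple collection} if they generate $\cD$ as a triangulated category, $\Hom^{n}(s_i,s_j)=0$ for $n<0$, and $\Hom^0(s_i,s_j)=\delta_{ij}k$. The next lemma is a variant of the gluing in \cite{AP,CP}.

\begin{lemma}\label{lem:glue}
A simple collection defines exact functors $F_i:\cD\otimes\cC\to\cC$ with $F_i(s_j\boxtimes A)=\delta_{ij}A$. If $\cA$ is the heart of a bounded t-structure on $\cC$, then $\langle s_i\boxtimes\cA\rangle$ is the heart of a bounded t-structure on $\cD\otimes\cC$. An object $E$ lies in a given range of degrees if and only if all $F_iE$ do.
\end{lemma}

\begin{proof}
Take a strictly unital minimal $A_\infty$-model of the category with objects $s_i$. An operation applied to at least two elements of positive degree has positive degree. So projection to degree zero is an $A_\infty$-functor. Tensoring it with $\cC$ gives the $F_i$.

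Every object is an iterated extension of objects $s_i\boxtimes A[n]$ with $A\in\cA$. Consider two consecutive factors in the wrong order, that is, an extension of $s_i\boxtimes A[n]$ by $s_j\boxtimes A'[n']$ with $n>n'$. By \eqref{eq:kunneth} it splits unless $i=j$ and $n=n'+1$. In that case it is given by a morphism $u:A\to A'$, and it is also an extension of $s_i\boxtimes\operatorname{coker}(u)[n']$ by $s_i\boxtimes\ker(u)[n]$. So the two factors can always be exchanged, and finitely many exchanges put all factors in order. By \eqref{eq:kunneth} there are no negative morphisms within $\langle s_i\boxtimes\cA\rangle$. It is therefore a heart, by \cite[Lemma 3.2]{Bri}. The $F_i$ map it to $\cA$, and they all vanish only on its zero object. This gives the last assertion.
\end{proof}

We define $\cl(E)=\sum_i[s_i]\otimes\cl(F_iE)$. Then $\cl(M\boxtimes A)=[M]\otimes\cl(A)$, so this map does not depend on the collection. Given $\sigma_\cC$, let $G(\phi)$ consist of the objects $E$ with $F_iE\in P_\cC(\phi)$ for all $i$. Apply the lemma to the hearts of $\sigma_\cC$, and truncate $E$ between the finitely many phases which occur in the $F_iE$. This shows that $G$ is a slicing, with
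\[
G((\phi,\phi+1])=\langle s_i\boxtimes P_\cC((\phi,\phi+1])\rangle .
\]
We call $G$ the \emph{glued slicing}.

\subsection{Products for finite hearts}
\begin{defn}
Let $\sigma_\cD$ be a stability condition with respect to $K_0(\cD)$. A phase $\psi$ is \emph{regular} if $P_\cD(\psi)=0$ and $P_\cD((\psi,\psi+1])$ has finite length, with finitely many simple objects, each with endomorphism ring $k$. We call $\sigma_\cD$ \emph{generically finite} if the regular phases are dense.
\end{defn}

For regular $\psi$ the simple objects form a simple collection, and they are stable with phases in the open interval $(\psi,\psi+1)$. Hence the regular phases form an open set. By (F3), $\sigma_X$ is generically finite when $X$ has infinite area.

\begin{thm}\label{thm:finite}
If $\sigma_\cD$ is generically finite, then it has a unique product with every $\sigma_\cC$. The product depends continuously on the pair $(\sigma_\cD,\sigma_\cC)$.
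\end{thm}

The proof is given in Section \ref{sec:proof}, and is independent of Sections \ref{sec:open}--\ref{sec:rel}. For an object $E$ which is semistable for the product $(Z,Q)$, and for $f\in\Hom(K_0(\cD),\C)$, put
\[
\Phi_f(E)=\frac{(f\otimes Z_\cC)(E)}{Z(E)} .
\]

\begin{lemma}\label{lem:leaf}
Let $\psi$ be regular, with simple objects $t_j$ and dual basis $f_j$. Put $h_j=\im(e^{-i\pi\psi}Z_\cD(t_j))>0$. Let $0\ne E\in Q(t)$.
\begin{enumerate}
\item $E\in\langle t_j\boxtimes P_\cC((t-\psi-1,t-\psi])\rangle$. In particular, $E$ is an extension of products of semistable objects with total phases in $(t-1,t+1)$.
\item $0\le-\im\big(e^{i\pi\psi}\Phi_{f_j}(E)\big)\le1/h_j$ for all $j$.
\item If $Q'$ is the slicing of the product of $\sigma'_\cD$ and $\sigma'_\cC$, then
\[
d(Q,Q')\le1+d(P_\cD,P'_\cD)+d(P_\cC,P'_\cC).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $t_j\boxtimes P_\cC(>t-\psi)\subset Q(>t)$ and $t_j\boxtimes P_\cC(\le t-\psi-1)\subset Q(<t)$. So (1) follows from Lemma \ref{lem:glue} by orthogonality, and (3) follows from (1).

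Since $\Phi_{f_j}(E)=Z_\cC(F_jE)/Z(E)$, (1) also gives the first inequality in (2). For any $\chi\in\R$ put $y_\chi=\im(e^{-i\pi\chi}Z_\cD)$ and $I_\chi=-\im(e^{i\pi\chi}\Phi_{y_\chi}(E))$. Since $y_\psi=\sum h_jf_j$, the number $I_\psi$ is the sum of the non-negative terms $-h_j\im(e^{i\pi\psi}\Phi_{f_j}(E))$. By density of the regular phases, $I_\chi\ge0$ for all $\chi$. Finally, $Z_\cD=e^{i\pi\psi}(y_{\psi-1/2}+iy_\psi)$. The real part of the identity $\Phi_{Z_\cD}(E)=1$ therefore reads $I_{\psi-1/2}+I_\psi=1$. This gives the second inequality.
\end{proof}

\subsection{A Schwarz lemma}
The following statement holds in any triangulated category. Its point is that the constant depends on nothing but $L$.

\begin{prop}\label{prop:schwarz}
Let $\sigma_\zeta=(Z+\zeta W,P_\zeta)$, $|\zeta|<1$, be a continuous family of stability conditions with $d(P_\zeta,P_0)\le L$. Then $|W(E)|\le K(L)|Z(E)|$ for every $\sigma_0$-semistable $E$, where $K(L)=8^{16\pi L}$.
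\end{prop}

\begin{proof}
Let $\kappa$ be the supremum of $|W(E)/Z(E)|$ over $\sigma_0$-semistable $E$. It is finite by the support property, and we may assume $\kappa>1$. Choose $E\in P_0(\phi)$ with $|W(E)/Z(E)|>\kappa/2$. By Lemma \ref{lem:local}, the function $u(\zeta)=\phi^+_\zeta(E)-\phi$ is subharmonic. So $M(r)=\max_{|\zeta|=r}u(\zeta)$ is a convex function of $\log r$, and it is bounded by $L$.

By Theorem \ref{thm:def}, $d(P_\zeta,P_0)\le\frac1\pi\arcsin(\kappa|\zeta|)$ for $\kappa|\zeta|\le1/4$. This gives $M(\frac1{32\kappa})\le\frac1{16\pi}$. It also shows that, for such $\zeta$, the phases of $E$ stay within $1/8$ of $\phi$, so that
\[
u(\zeta)\ge\tfrac1\pi\arg\big(1+\zeta W(E)/Z(E)\big).
\]
Hence $M(\frac1{4\kappa})\ge\frac1\pi\arcsin\frac18\ge\frac1{8\pi}$. By convexity, the slope of $M$ in $\log r$ is at least $1/(16\pi\log8)$ for $r\ge\frac1{4\kappa}$. Letting $r\to1$ gives $\log(4\kappa)\le16\pi L\log8$.
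\end{proof}

\section{Opening a cylinder}\label{sec:open}

In this section we approximate $S$ by surfaces of infinite area and prove the estimates \eqref{eq:intro}. We write $\cD=\cF(S)$, $\Gamma=\Gamma_S$ and $\sigma_S=(z,P)$. Constants may depend on $S$ and $\sigma_\cC$, but not on the size of the holes.

\subsection{The surfaces $S_\beta$}
By Masur's theorem \cite{Mas}, $S$ contains a cylinder of closed geodesics. We take a maximal one, so that each of its boundary components contains a singular point. After rotating and scaling, the cylinder is vertical, of width $1$ and circumference $\ell$. Cut it along a horizontal segment with non-singular ends to get a rectangle $R=[0,1]\times[0,\ell]\subset\C$. Choose singular points $p_1$ on its left side and $p_2$ on its right side. They may be the same point of $S$. Put
\[
B=\big\{\beta=\eps e^{i\pi(1/2+\theta)}:\ 0<\eps\le\eps_0,\ |\theta|\le3/5\big\},
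\]
where $\eps_0$ is sufficiently small.

For $\beta\in B$, translate the upper arc of $\partial R\setminus\{p_1,p_2\}$ by $\beta$, and join $p_j$ to $p_j+\beta$ by a segment $e_j$. As $\beta$ does not point straight down, the result bounds a simple polygon $R_\beta$. Glue $R_\beta$ into $S$ in place of $R$. We obtain a compact flat surface $S^\circ_\beta$ with boundary $e_1\cup e_2$. Attach a half-plane along each $e_j$, and an infinite chain of half-planes along each remaining boundary ray. This gives a flat surface $S_\beta$ of infinite area. A geodesic which leaves $S_\beta^\circ$ never returns.

Choose a smooth function $\chi$ on $R\setminus\{p_1,p_2\}$ which is $0$ near the lower arc of the boundary and $1$ near the upper arc. Away from small discs around $p_1$ and $p_2$, which shrink with $\eps$, the map $\zeta\mapsto\zeta+\beta\chi(\zeta)$ embeds $R$ in $R_\beta$. Extend its inverse over these discs, and by the identity outside the cylinder. We get a map $\kappa_\beta:S^\circ_\beta\to S$ which collapses $e_j$ to $p_j$ and is a graded diffeomorphism between the smooth interiors. Over every compact subset of the smooth part of $S$, it converges smoothly to an isometry as $\eps\to0$.

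The category $\cD'=\cF(S_\beta)$ does not depend on $\beta$, and $e_1,e_2$ are its boundary arcs. By (F4), $\kappa_\beta$ induces a functor $\pi:\cD'\to\cD$ which is the dg quotient by $e_1$ and $e_2$. We regard functionals on $\Gamma$ as functionals on $K_0(\cD')$ through $\pi$. The flat structure of $S_\beta$ gives a stability condition
\[
\sigma_\beta=(z+\beta w,\,P_\beta),
\]
which is continuous in $\beta$ by (F2). Here $w=[d\chi]$ is the intersection number with an arc in $R_\beta$ from $e_1$ to $e_2$, counted positively for upward crossings. Let $\lambda\in\Hom(\Gamma,\Z)$ be the intersection number with the core of the cylinder, counted positively for leftward crossings.

\begin{lemma}\label{lem:collapse}
Let $\delta>0$. If $\beta\in B$ is small enough, then $\pi(P_\beta(\psi))\subset P((\psi-\delta,\psi+\delta))$ for all $\psi$.
\end{lemma}

\begin{proof}
It suffices to consider a saddle connection or closed geodesic $\gamma$ of phase $\psi$. Fix $r$ such that the discs of radius $r$ around the singular points of $S$ are disjoint cones, and let $\rho\ll r$. For small $\beta$, the curve $\kappa_\beta(\gamma)$ has arbitrarily small curvature outside the discs of radius $\rho$, and its phase there is arbitrarily close to $\psi$. These bounds are uniform in $\gamma$.

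Let $\gamma_0$ be a component of the intersection of $\kappa_\beta(\gamma)$ with an $r$-disc, and suppose that it enters the $\rho$-disc. At an end on the outer circle, $\gamma_0$ makes an angle $O(\rho/r)$ with the radius. It is not closed, because a loop around a cone point admits no grading. If both of its ends are at the cone point, then $\pi(\gamma)=0$. If exactly one is, we replace $\gamma_0$ by a radius.

In the remaining case we replace $\gamma_0$ by two radii, joined by a small arc around the cone point. The angle $\Omega$ of this arc is prescribed by the homotopy class. The old and the new path lift to embedded arcs with the same endpoints in the universal cover of the punctured disc. So the total changes of phase along them agree up to $O(\rho/r)$. This change is nearly zero for $\gamma_0$, and is $\pm(|\Omega|/\pi-1)$ for the new path. Hence $|\Omega|=\pi+O(\rho/r)$, and the new path can be smoothed so that its phase is $\psi+O(\rho/r)$. Now apply Lemma \ref{lem:transverse}.
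\end{proof}

\subsection{A uniform support property}
Put $\cT=\cD\otimes\cC$ and $\cT'=\cD'\otimes\cC$, and write $\pi$ also for $\pi\otimes\mathrm{id}:\cT'\to\cT$. Let $\tau_\beta=(Z_\beta,Q_\beta)$ be the product of $\sigma_\beta$ and $\sigma_\cC$, given by Theorem \ref{thm:finite}. Thus
\[
Z_\beta=Z+\beta\,w\otimes Z_\cC,\qquad\text{where } Z=z\otimes Z_\cC .
\]
For $E\in\cT'$, let $\overline\cl(E)$ be the image of $\cl(E)$ in $\Gamma\otimes\Gamma_\cC$.

\begin{prop}\label{prop:support}
We have $\|\overline\cl(E)\|\le K|Z_\beta(E)|$ for all $\beta\in B$ and all $\tau_\beta$-semistable $E$. In particular, $|\Phi_f(E)|\le K\|f\|$ for $f\in\Hom(\Gamma,\C)$.
\end{prop}

\begin{proof}
Represent a basis of $\Hom(\Gamma,\C)$ by closed twisted $1$-forms on $S$ which vanish near the singular points. Their pull-backs by $\kappa_\beta$ are bounded independently of $\beta$. Integrating over geodesics gives
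\[
|f(M)|\le K\|f\|\,|(z+\beta w)(M)|
\]
for all $\sigma_\beta$-semistable $M$. By Theorem \ref{thm:def}, there is $r>0$, independent of $\beta$, with the following property. For $\|f\|\le r$, the central charge $z+\beta w+f$ belongs to a deformation $\sigma_{\beta,f}$ of $\sigma_\beta$ at distance less than $1/8$. By (F2), $\sigma_{\beta,f}$ comes from a flat structure on the same marked surface, so it is generically finite. Decreasing $r$, we likewise have deformations $\sigma_{\cC,g}$ of $\sigma_\cC$ with central charge $Z_\cC+g$, for $g\in\Hom(\Gamma_\cC,\C)$ with $\|g\|\le2r$.

The products of $\sigma_{\beta,f}$ and $\sigma_{\cC,g}$ form a continuous family. By Lemma \ref{lem:leaf}(3), any two of their slicings have distance less than $2$. Let $\tau^g$ be the member with $f=0$, and let $Z^g$ and $m^g$ be its central charge and mass. Apply Proposition \ref{prop:schwarz} to the discs $\zeta\mapsto(\zeta f,g)$ and $\zeta\mapsto(0,g+\zeta g')$. For $\|g\|\le r$ and $\tau^g$-semistable $E'$, we get
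\begin{align*}
|(f\otimes(Z_\cC+g))(E')|&\le K\|f\|\,|Z^g(E')|,\\
|((z+\beta w)\otimes g')(E')|&\le K\|g'\|\,|Z^g(E')|.
\end{align*}
By the second inequality and Lemma \ref{lem:local}, $m^g(E)\le Km^0(E)$ for every object $E$. Let $E$ be $\tau_\beta$-semistable, and sum the first inequality over its HN factors for $\tau^g$. This gives $|(f\otimes(Z_\cC+g))(E)|\le K\|f\|\,|Z_\beta(E)|$. Subtracting the case $g=0$ bounds $(f\otimes g)(E)$ for all $f$ and $g$.
\end{proof}

\subsection{Convergence of phases}
We now take the holes parallel to the cylinder. For $\beta=i\eps$ we write $\tau_\eps=(Z_\eps,Q_\eps)$ for $\tau_\beta$, and $m_\eps$ for its mass.

\begin{prop}\label{prop:cauchy}
Every $\tau_\eps$-semistable $E$ satisfies $|\re\Phi_w(E)|\le K\eps^{-1/2}$. Consequently there is a constant $K_0$ such that
\[
d(Q_\eps,Q_{\eps'})\le\delta_\eps:=K_0\sqrt\eps\qquad\text{for }0<\eps'\le\eps\le\eps_0 .
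\]
\end{prop}

\begin{proof}
The polygon $R_{i\eps}$ closes up to a straight cylinder of circumference $L=\ell+\eps$. For $n\in\Z$ put
\[
v_n=p_2-p_1+inL .
\]
The segments with holonomy $v_n$ which start on $e_1$ cross this cylinder and end on $e_2$. They fill a band of width $\eps/|v_n|$, and they extend to leaves which go to infinity in both directions. The intersection number with such a leaf is $w+n\lambda$.

For a regular direction close to that of $v_n$, a slightly narrower band persists. It lies in one of the strips of (F3). Apply Lemma \ref{lem:leaf}(2) to that strip, and let the direction tend to that of $v_n$. Omitting $E$ from the notation, we obtain
\begin{equation}\label{eq:band}
0\le-\im\big(v_n(\Phi_w+n\Phi_\lambda)\big)\le|v_n|^2/\eps .
\end{equation}
The middle term equals
\[
-\im(v_0\Phi_w)-n\big(\im(v_0\Phi_\lambda)+L\re\Phi_w\big)-n^2L\re\Phi_\lambda .
\]
Use the first inequality of \eqref{eq:band} for $n$ and $-n$, and the second for $n=0$. For $n\ge1$ this gives
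\[
n\,\big|\im(v_0\Phi_\lambda)+L\re\Phi_w\big|\le|v_0|^2/\eps+n^2L|\Phi_\lambda| .
\]
Now $\lambda$ is defined on $\Gamma$, so $|\Phi_\lambda|\le K$ by Proposition \ref{prop:support}. Taking $n=\lceil\eps^{-1/2}\rceil$ proves the first assertion. Since $\frac{d}{d\eps}\arg Z_\eps(E)=\re\Phi_w(E)$ and $\eps^{-1/2}$ is integrable, the second follows from Lemma \ref{lem:local}.
\end{proof}

\section{Products for punctured Riemann surfaces}

In this section we let $\eps$ tend to zero and prove Theorem \ref{thm:intro}.

\subsection{Massless objects}
Let $\cN\subset\cT'$ be the triangulated subcategory generated by the objects $e_j\boxtimes A$.

\begin{lemma}\label{lem:N}
The subcategory $\cN$ is thick, and $\pi$ identifies $\cT$ with $\cT'/\cN$. The HN filtration of an object of $\cN$ for $\tau_\eps$ lies in $\cN$, and both the filtration and its phases are independent of $\eps$. Each of these phases has the form $\phi+1/2$ with $P_\cC(\phi)\ne0$.
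\end{lemma}

\begin{proof}
Grade $e_1$ and $e_2$ to have phase $1/2$. They are distinct stable objects of the same phase, so they form a simple collection in the subcategory they generate. The glued slicing $G$ on $\cN$ satisfies $G(>\phi)\subset Q_\eps(>\phi+1/2)$ and $G(\le\phi)\subset Q_\eps(\le\phi+1/2)$ for all $\phi$ and $\eps$. This proves the assertions about HN filtrations. A triangulated category with a bounded t-structure is idempotent complete \cite{LC}, so $\cN$ is thick. Finally, dg quotients commute with tensor products over a field and induce Verdier quotients \cite[\S1.6]{Dri}.
\end{proof}

In particular $\overline\cl$ descends to $K_0(\cT)$, and this is the class map that we use on $\cT$.

\begin{prop}\label{prop:massless}
If $X\in\cT'$ and $m_\eps(X)\to0$ as $\eps\to0$, then $X\in\cN$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:support} and discreteness, there is $c>0$ such that every $\tau_\beta$-semistable $E'$ with $|Z_\beta(E')|<c$ has $Z(E')=0$.

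Fix a small $\eps$, and let $E\in Q_\eps(t)$ be an HN factor of $X$. We show that $\pi E=0$. Consider the path $\beta(\theta)=\eps e^{i\pi(1/2+\theta)}$, $|\theta|\le3/5$. For a $\tau_{\beta}$-semistable object we have
\[
\Big|\frac{d}{d\theta}\log Z_{\beta}\Big|=\pi|\beta\Phi_w|=\pi|1-\Phi_z|\le K .
\]
By Lemma \ref{lem:local}, the mass of $E$ along the path is at most $Km_\eps(X)$. This is less than $c$ if $\eps$ is small. So $Z$ vanishes on all HN factors of $E$ along the path, and the central charges of these factors are fixed multiples of $\beta(\theta)$. By Lemma \ref{lem:local} again, the functions $\phi^\pm_{\beta(\theta)}(E)-\theta$ are locally constant. Hence $E\in Q_{\beta(\theta)}(t+\theta)$ for all $\theta$.

Let $\beta_\pm=\beta(\pm3/5)$. Choose $\eta$ such that $\psi_\pm=\pm3/5+\eta$ is regular for $\sigma_{\beta_\pm}$, for both signs. Put $\cA=P_\cC((t-\eta-1,t-\eta])$. By Lemma \ref{lem:leaf}(1),
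\[
E\in\big\langle P_{\beta_\pm}((\psi_\pm,\psi_\pm+1])\boxtimes\cA\big\rangle
\]
for both signs, with the same heart $\cA$. We may assume that Lemma \ref{lem:collapse} holds with $\delta=1/10$. Then
\[
\pi E\in\big\langle P(>\tfrac12+\eta)\boxtimes\cA\big\rangle\cap\big\langle P(<\tfrac12+\eta)\boxtimes\cA\big\rangle .
\]
By \eqref{eq:kunneth} there are no non-zero morphisms from the first subcategory to the second. Therefore $\pi E=0$.
\end{proof}

\subsection{Limiting t-structures}
By Proposition \ref{prop:cauchy}, the limits $\phi_0^\pm(E)=\lim_{\eps\to0}\phi^\pm_\eps(E)$ exist, and $|\phi^\pm_0-\phi^\pm_\eps|\le\delta_\eps$. Define extension-closed subcategories, each including the zero object, by
\[
\cT'_{>\phi}=\{E:\phi_0^-(E)>\phi\},\qquad \cT'_{<\phi}=\{E:\phi_0^+(E)<\phi\} .
\]
Call $\phi$ \emph{generic} if the line $e^{i\pi\phi}\R$ contains no non-zero value of $Z$ or of $iZ_\cC$. This excludes only countably many $\phi$. We will use repeatedly that
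\begin{equation}\label{eq:thin}
m_\eps(E)\le2|Z_\eps(E)|\quad\text{if}\quad\phi^+_\eps(E)-\phi_\eps^-(E)\le1/2 .
\end{equation}

\begin{prop}\label{prop:tstr}
Let $\phi$ be generic.
\begin{enumerate}
\item The pair $(\cT'_{>\phi},\cT'_{<\phi})$ is a bounded t-structure on $\cT'$, and its truncations preserve $\cN$.
\item On its heart we have $\im(e^{-i\pi\phi}Z)\ge0$, with equality exactly for the objects of $\cN$.
\item The essential images $\cT_{>\phi}=\pi(\cT'_{>\phi})$ and $\cT_{<\phi}=\pi(\cT'_{<\phi})$ form a bounded t-structure on $\cT$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Orthogonality, compatibility with shifts and boundedness follow from the same properties of $Q_\eps$. By Lemma \ref{lem:N}, objects of $\cN$ have truncations in $\cN$. It remains to truncate an arbitrary object $E$.

Choose $\eps_1$ with $\delta_{\eps_1}<1/32$. The parts of $E$ of $\tau_{\eps_1}$-phase above $\phi+1/16$ and below $\phi-1/16$ already lie in $\cT'_{>\phi}$ and $\cT'_{<\phi}$. So we may assume that $E\in Q_\eps((\phi-1/8,\phi+1/8))$ for all $\eps\le\eps_1$. By \eqref{eq:thin}, $m_\eps(E)$ is bounded as $\eps\to0$. By Proposition \ref{prop:support}, the values of $Z$ on the HN factors of $E$ for all these $\tau_\eps$ lie in one finite set. The non-zero elements of this set have distance at least some $\eta>0$ from the line $e^{i\pi\phi}\R$.

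Let $E'$ be such a factor, of phase $\phi'$. We have $Z(E')=Z_\eps(E')(1-i\eps\Phi_w(E'))$. So Proposition \ref{prop:cauchy} gives
\[
\big|\im(e^{-i\pi\phi'}Z(E'))\big|=\eps\,|\re\Phi_w(E')|\,|Z_\eps(E')|\le K\sqrt\eps\,m_\eps(E).
\]
If $|\phi'-\phi|\le2\delta_\eps$, the distance from $Z(E')$ to $e^{i\pi\phi}\R$ is therefore $O(\sqrt\eps)$. For small $\eps$ this forces $Z(E')=0$.

Fix such an $\eps$, and let $X$ be the part of $E$ with $\tau_\eps$-phases in $[\phi-2\delta_\eps,\phi+2\delta_\eps]$. Then $Z(X)=0$, so $Z_{\eps'}(X)\to0$ as $\eps'\to0$. By \eqref{eq:thin} we get $m_{\eps'}(X)\to0$, and so $X\in\cN$ by Proposition \ref{prop:massless}. Hence $X$ can be truncated. The parts of $E$ above and below $X$ lie in $\cT'_{>\phi}$ and $\cT'_{<\phi}$ respectively. This proves (1).

(2) An object $E$ of the heart lies in $Q_\eps([\phi+\eta,\phi+1-\eta])$ for some $\eta>0$ and all small $\eps$. Hence $\im(e^{-i\pi\phi}Z_\eps(E))\ge\sin(\pi\eta)\,m_\eps(E)$. Let $\eps\to0$. We get the inequality, and equality implies $E\in\cN$ by Proposition \ref{prop:massless}. Conversely, $Z$ vanishes on $\cN$.

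(3) Only orthogonality needs proof. By (2), the objects of $\cN$ in the heart are closed under subobjects. A morphism from $\pi E$ to $\pi F$, with $E\in\cT'_{>\phi}$ and $F\in\cT'_{<\phi}$, is given by a diagram $E\to F'\leftarrow F$ in which the second arrow has its cone $X$ in $\cN$. The first arrow factors through the truncation $F'_{>\phi}$. The cohomology objects of $F'_{>\phi}$ embed in those of $X$, so $F'_{>\phi}\in\cN$. Hence the morphism is zero.
\end{proof}

\subsection{Main theorem}
\begin{thm}\label{thm:main}
Let $Q(t)$ be the intersection of the subcategories $\cT_{>\phi}\cap\cT_{<\phi'}$ over all generic $\phi<t<\phi'$. Then $(Z,Q)$ is a stability condition on $\cF(S)\otimes\cC$. It is the unique product of $\sigma_S$ and $\sigma_\cC$.
\end{thm}

\begin{proof}
The axioms on shifts and on vanishing of morphisms follow from Proposition \ref{prop:tstr}(3).

Let $\phi<\phi'<\phi+1/4$ be generic, and let $Y\in\cT_{>\phi}\cap\cT_{<\phi'}$ be non-zero. Since $\pi$ commutes with truncations, $Y=\pi Y'$ for some $Y'\in\cT'_{>\phi}\cap\cT'_{<\phi'}$. By Proposition \ref{prop:tstr}(2), $Z(Y)\neq0$. As $Z(Y)=\lim Z_\eps(Y')$, its phase lies in $[\phi,\phi']$. Proposition \ref{prop:support} and \eqref{eq:thin} give $\|\overline\cl(Y')\|\le K|Z_\eps(Y')|$ for small $\eps$. Hence
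\begin{equation}\label{eq:limsupport}
\|\cl(Y)\|\le K|Z(Y)| .
\end{equation}
This proves that $Z(Q(t))\subset\R_{\geq0}\,e^{i\pi t}$, that $Z$ does not vanish on non-zero objects of $Q(t)$, and that the support property holds.

By \eqref{eq:limsupport} and discreteness, $|Z(Y)|\ge c$ for a constant $c>0$. So truncating $Y$ at finitely many generic phases produces at most $2|Z(Y)|/c$ non-zero pieces. Choose the phases so that the number of pieces is maximal. Then each piece lies in $\cT_{>\phi''}$ or in $\cT_{<\phi''}$ for every generic $\phi''$, and so lies in some $Q(t)$. This is an HN filtration of $Y$. Every object has a finite filtration, in decreasing order of phase, by objects such as $Y$. Hence $(Z,Q)$ is a stability condition.

Next let $M\in P(\psi)$ and $A\in P_\cC(\phi)$. Let $0<\delta<1/4$, and take $\eps$ so small that Lemma \ref{lem:collapse} holds for $\delta$. Write $M=\pi M'$, and let $M_1\to M'\to M_2$ be the truncation of $M'$ at $\psi+2\delta$ for $\sigma_{i\eps}$. Then $\pi M_1\in P(>\psi+\delta)$, so the map $\pi M_1\to M$ vanishes. Thus $\pi M_1[1]$ is a summand of $\pi M_2\in P(<\psi+3\delta)$, which forces $\pi M_1=0$. The dual argument applies at $\psi-2\delta$. So we may assume that the phases of $M'$ are within $2\delta$ of $\psi$. The limiting phases $\phi_0^\pm(M'\boxtimes A)$ are then within $2\delta+\delta_\eps$ of $\psi+\phi$. Since $\delta$ and $\eps$ can be arbitrarily small, $M\boxtimes A\in Q(\psi+\phi)$.

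Finally, let $(Z,Q')$ be another product, and let $E\in Q(t)$ and $\eta>0$. For small $\eps$, $E$ has a lift in $Q_\eps((t-\eta,t+\eta))$. By Lemmas \ref{lem:leaf}(1) and \ref{lem:collapse}, $E$ is an extension of products of semistable objects with total phases within $1+2\eta$ of $t$. Hence $Q(t)\subset Q'([t-1,t+1])$, and $Q=Q'$ by Lemma \ref{lem:unique}(1).
\end{proof}

\section{Relation to higher dimensions and mirror symmetry}\label{sec:rel}

In this section we deduce Corollary \ref{cor:intro} and return to mirror symmetry.

\begin{proof}[Proof of Corollary \ref{cor:intro}]
By Theorem \ref{thm:main} and induction, $\cF(S_1)\otimes\dots\otimes\cF(S_n)$ has a stability condition whose central charge is the tensor product of the period maps. Products of semistable objects are semistable for it, and phases add. This category has a bounded t-structure, so it is idempotent complete \cite{LC}.

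Each $\cF(S_j)$ is the derived wrapped Fukaya category of $\Sigma_j$; see \cite{HKK,LP2}. The K\"unneth functor for wrapped Fukaya categories is fully faithful, and the cocores of a product of Weinstein manifolds, which are products of cocores, generate \cite{GPS}. So the tensor product is the split-closed derived wrapped Fukaya category of $\Sigma_1\times\dots\times\Sigma_n$.
\end{proof}

\begin{example}
Let $\Sigma$ be the four-punctured sphere and let $\xi$ have four simple poles, so that $S$ is a pillowcase. Take it to be rectangular. The horizontal and vertical core curves meet twice, and cutting along them gives two pair-of-pants decompositions related as in \cite[Section 11]{CHL}. The two curves are stable, of phases $0$ and $1/2$. On $\Sigma^n$, products of these curves are special Lagrangian tori. By Corollary \ref{cor:intro}, all of them are semistable for a single stability condition.
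\end{example}

\begin{example}
The flat torus with $n$ punctures is mirror to a cycle $I_n$ of $n$ projective lines \cite{LP1}. Theorem \ref{thm:main} thus gives product stability conditions on $D^b\mathrm{Coh}(I_n)\otimes\cC$ for every $\cC$. This is an analogue of Liu's theorem \cite{Liu} for a singular curve and arbitrary coefficients.
\end{example}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:proof}

As in \cite{Liu}, we first construct an auxiliary stability condition with the correct imaginary part, and then correct its real part using an inequality of Bogomolov type.

The regular phases are open and dense. Rotating $\sigma_\cD$ and $\sigma_\cC$ in opposite directions does not change the notion of product. So we may assume that $0$ and $\pm1/2$ are regular. Write $Z_\cD=x+iy$ and $Z_\cC=a+ib$, and abbreviate $x\otimes a$ to $xa$, and so on. The required central charge is
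\[
Z=(xa-yb)+i(xb+ya).
\]

\subsection{An auxiliary stability condition}
Let $s_j$ be the simple objects of $P_\cD((-1/2,1/2])$. Let $F_j$ and $G$ be the associated functors and glued slicing. Put $\cA=P_\cC((-1/2,1/2])$ and $\cB=G((-1/2,1/2])$.

Since $x(s_j)>0$, the slicing $G$ and the central charge $xa+i\,xb=\sum x(s_j)\,Z_\cC\circ F_j$ form a stability condition. The support property holds because the numbers $Z_\cC(F_jE)$ lie on one ray for semistable $E$. With $p=\max|y(s_j)|/x(s_j)$ we have
\begin{equation}\label{eq:ya}
|ya|\le p\cdot xa\qquad\text{on }\cB .
\end{equation}
Rotate this stability condition by a right angle, apply Lemma \ref{lem:real} with $h=-ya$, and rotate back. We obtain a stability condition
\[
\sigma^0=(Z^0,P^0),\qquad Z^0=xa+i(xb+ya),\qquad P^0((-\tfrac12,\tfrac12])=\cB .
\]

For $\psi,\phi\in(-1/2,1/2)$, define $\psi\oplus\phi\in(-1/2,1/2)$ by
\[
\tan\pi(\psi\oplus\phi)=\tan\pi\psi+\tan\pi\phi .
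\]
Put $\psi\oplus\frac12=\frac12$, and extend by letting integer shifts in either variable shift the result. For $\psi\notin\frac12+\Z$, the function $\phi\mapsto\psi\oplus\phi$ is continuous and strictly increasing, and it vanishes at $-\psi$. Thus $\psi\oplus\phi$ has the same sign as $\psi+\phi$. Moreover, if $0<\psi<1$, $\psi\neq\frac12$ and $|\alpha|<\frac12$, then $\alpha<\psi\oplus\alpha<\alpha+1$.

\begin{lemma}\label{lem:slopes}
If $M\in P_\cD(\psi)$ and $A\in P_\cC(\phi)$, then $M\boxtimes A\in P^0(\psi\oplus\phi)$.
\end{lemma}

\begin{proof}
We may assume that $|\psi|<1/2$ and $-1/2<\phi\le1/2$, so that $X=M\boxtimes A$ lies in $\cB$. If $\phi=1/2$, then $xa(X)=0$ and we are done. Otherwise $Z^0(X)$ has phase $\psi\oplus\phi$. Let $Y\subset X$ be a subobject in $\cB$. Then $F_jY$ is a subobject of $F_jX\in P_\cC(\phi)$, so
\[
xb(Y)\le\tan(\pi\phi)\,xa(Y).
\]
Choose a regular $\psi'\in(\psi,1/2)$, and let $\cB'$ be the heart glued from $P_\cD((\psi'-1,\psi'])$ and $\cA$. Then $X\in\cB'$ and $\cB\subset\langle\cB'[1],\cB'\rangle$. The triangle $(X/Y)[-1]\to Y\to X$ shows that $Y$ also lies in $\langle\cB',\cB'[-1]\rangle$. Hence $Y\in\cB'$. The functional $(y-\tan(\pi\psi')x)\otimes a$ is non-positive on the generators of $\cB'$, and so on $Y$. Letting $\psi'\to\psi$, we get
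\[
ya(Y)\le\tan(\pi\psi)\,xa(Y).
\]
The sum of the two inequalities shows that $Y$ does not destabilize $X$.
\end{proof}

\begin{lemma}\label{lem:bog}
If $E$ is $\sigma^0$-semistable and $\re Z^0(E)>0$, then $yb(E)\le p\,|\im Z^0(E)|$.
\end{lemma}

\begin{proof}
We may assume that $E$ has phase $\alpha\in(-1/2,1/2)$. Let $t_j$ be the simple objects of $P_\cD((0,1])$, with functors $F'_j$. By Lemma \ref{lem:slopes},
\[
t_j\boxtimes P_\cC(>\alpha)\subset P^0(>\alpha),\qquad t_j\boxtimes P_\cC(\le\alpha-1)\subset P^0(<\alpha).
\]
By orthogonality and Lemma \ref{lem:glue}, $F_j'E\in P_\cC((\alpha-1,\alpha])$. Hence $b(F'_jE)\le\tan(\pi\alpha)\,a(F'_jE)$. Multiply by $y(t_j)>0$ and sum over $j$. Using \eqref{eq:ya}, we get
\[
yb(E)\le\tan(\pi\alpha)\,ya(E)\le p\,|\tan\pi\alpha|\,xa(E)=p\,|\im Z^0(E)| .\qedhere
\]
\end{proof}

\subsection{The product}
By Lemma \ref{lem:bog}, we may apply Lemma \ref{lem:real} to $\sigma^0$ with $h=-yb$. This gives a stability condition $\tau^0=(Z,Q^0)$ with $Q^0((0,1])=P^0((0,1])$.

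For $\theta\in\R$, repeat the construction with all phases of $\sigma_\cC$ lowered by $\theta$, and raise the phases of the result by $\theta$. We obtain $\tau^\theta=(Z,Q^\theta)$, with the same central charge $Z$. By Lemma \ref{lem:slopes},
\begin{equation}\label{eq:sides}
P_\cD(\psi)\boxtimes P_\cC(\phi)\subset
\begin{cases}Q^\theta(>\theta)&\text{if }\psi+\phi>\theta,\\ Q^\theta(\le\theta)&\text{if }\psi+\phi\le\theta.\end{cases}
\end{equation}
Consider the following condition on a stability condition $(Z,Q)$:
\begin{equation}\tag{$*_\theta$}
G((\theta-\tfrac12,\theta+\tfrac12])\subset Q((\theta-1,\theta+1]).
\end{equation}
By Lemma \ref{lem:unique}(3), at most one stability condition with central charge $Z$ satisfies $(*_\theta)$. By \eqref{eq:sides}, $\tau^\theta$ does.

We claim that $\tau^0$ satisfies $(*_\theta)$ for small $|\theta|$. For such $\theta$, Lemma \ref{lem:slopes} shows that the generators $s_j\boxtimes A$ of the left side lie in $P^0([-3/4,3/4])$. By the last part of Lemma \ref{lem:real}, this subcategory lies in $Q^0((-1+\delta,1-\delta))$ for some $\delta>0$. This proves the claim, and so $\tau^\theta=\tau^0$ for small $|\theta|$. The same argument applies near any other value of $\theta$. Hence $\tau^\theta$ is independent of $\theta$. Now \eqref{eq:sides}, for all $\theta$, says that $\tau^0$ is a product. Every product satisfies $(*_0)$, so it is unique.

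To prove continuity, let $(\sigma'_\cD,\sigma'_\cC)$ be close to $(\sigma_\cD,\sigma_\cC)$, with $\sigma'_\cD$ generically finite. Let $\tau'$ be the small deformation of $\tau^0$ with central charge $Z'_\cD\otimes Z'_\cC$. The phases of the $s_j$ lie strictly between $-1/2$ and $1/2$. So the heart $\langle s_j\boxtimes P'_\cC((-1/2,1/2])\rangle$ has phases in $(-1,1)$, both for $\tau'$ and for the product of $\sigma'_\cD$ and $\sigma'_\cC$. These two stability conditions agree by Lemma \ref{lem:unique}(3). \qed

\appendix
\section{General lemmas on stability conditions}\label{app}

The first lemma is a variant of the uniqueness criteria in \cite[Lemma 6.4]{Bri} and \cite{FLZ}.

\begin{lemma}\label{lem:unique}
Let $\sigma=(Z,P)$ and $\sigma'=(Z',P')$ be stability conditions.
\begin{enumerate}
\item If $Z=Z'$ and $P((0,1])\subset P'((-1,2])$, then $\sigma=\sigma'$.
\item If $\im Z=\im Z'$ and $d(P,P')<1$, then $P((0,1])=P'((0,1])$.
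\item If $Z=Z'$ and the heart of some bounded t-structure lies in both $P((\theta-1,\theta+1])$ and $P'((\theta-1,\theta+1])$, then $\sigma=\sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
In cases (1) and (2) we have $P((0,1])\subset P'((-1,2])$. By orthogonality, $P'(>1)\subset P(>0)$ and $P'(\le0)\subset P(\le1)$. Let $E\in P((0,1])$, and let $E_1\in P'((1,2])$ and $E_2\in P'((-1,0])$ be its outer truncations for $\sigma'$. The object $E_1$ lies in $P(>0)$, and is an extension of $E$ by an object of $P'(\le0)$. So $E_1\in P((0,1])$. Dually, $E_2\in P((0,1])$. Thus $\im Z\ge0\ge\im Z'$ on $E_1$ and $E_2$. It follows that $E_1\in P(1)\cap P'(2)$ and $E_2\in P(1)\cap P'(0)$. Under either hypothesis both objects vanish. So one heart contains the other, and they are equal.

For (3), take $\theta=0$. The aisle $U$ of the given t-structure lies in $P'(>-1)$, and $U^\perp$ lies in $P(\le0)$. Hence $P(>0)\subset U\subset P'(>-1)$. Similarly $P(\le0)\subset U^\perp[1]\subset P'(\le1)$. Now apply (1).
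\end{proof}

The second lemma is the usual local finiteness of walls.

\begin{lemma}\label{lem:local}
Fix an object $E$ and a stability condition $\sigma_0$. For $\sigma$ near $\sigma_0$, the HN filtration of $E$ for $\sigma$ refines that for $\sigma_0$. Each new factor is $\sigma_0$-semistable, with the phase of the old factor that it refines, and its class lies in a fixed finite set. Consequently the following hold.
\begin{enumerate}
\item Let $\sigma_t$ be a continuous path with smooth central charges, and let $g$ be continuous. If $|\frac d{dt}\arg Z_t(F)|\le\pi g(t)$ for all $\sigma_t$-semistable $F$, then $\phi_t^\pm(E)$ changes by at most $\int g$. If $|\frac d{dt}\log Z_t(F)|\le g(t)$ for all such $F$, then $\log m_t(E)$ changes by at most $\int g$.
\item In a continuous family with holomorphic central charges, $\phi^+(E)$ is subharmonic.
\end{enumerate}
\end{lemma}

\begin{proof}
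For the first assertion we may assume that $E\in P_0(\phi)$. If $d(P,P_0)<\eta<1/8$, the $\sigma$-factors of $E$ lie in $P_0((\phi-2\eta,\phi+2\eta))$. So their total $\sigma_0$-mass is at most $2|Z_0(E)|$. By the support property, the classes of their $\sigma_0$-factors lie in a finite set. For small $\eta$ all of these factors therefore have phase exactly $\phi$.

This bounds the Dini derivatives of the continuous functions in (1) by $g$. For (2), let $F$ be the top factor of $E$ at $\sigma_0$. Near $\sigma_0$, the function $\phi^+(E)$ is bounded below by the harmonic function $\frac1\pi\arg Z(F)$, with equality at $\sigma_0$. This gives the sub-mean value property.
\end{proof}

The last lemma changes the real part of a central charge while keeping the heart. Such deformations are studied systematically by Li \cite{Li1}.

\begin{lemma}\label{lem:real}
Let $\sigma=(Z,P)$ be a stability condition and let $h:\Gamma\to\R$ be additive. Suppose that $h(F)\ge-K|\im Z(F)|$ for all semistable $F$ with $\re Z(F)>0$. Then there is a stability condition $(Z+h,P_1)$ with $P_1((0,1])=P((0,1])$. Moreover, for some $\delta>0$,
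\[
P([\tfrac14,1])\subset P_1((\delta,1]),\qquad P((0,\tfrac34])\subset P_1((0,1-\delta)).
\]
\end{lemma}

\begin{proof}
By the support property, after enlarging $K$ we have $h\ge-K\im Z$ on $P((0,1/2])$ and $h\le K\im Z$ on $P([1/2,1])$. Put $Z_t=Z+th$. Suppose that for some $t\in[0,1]$ the heart $P((0,1])$ and $Z_t$ form a stability condition $\sigma_t$. Let $E$ in the heart be $\sigma_t$-semistable, with $I=\im Z(E)$. Let $E'\subset E$ be the part of $\sigma$-phase greater than $1/2$. Then
\begin{align*}
m_\sigma(E)&\le I+\re Z(E/E')-\re Z(E')\\
&\le(1+K)I+\re Z_t(E)-2\re Z_t(E').
\end{align*}
Semistability and $0\le\im Z(E')\le I$ imply that $-\re Z_t(E')\le|Z_t(E)|$. Hence $m_\sigma(E)\le(4+K)|Z_t(E)|$. So $\sigma_t$ has the support property with a constant independent of $t$. By Theorem \ref{thm:def} we can therefore increase $t$ in steps of a fixed size, and by Lemma \ref{lem:unique}(2) the heart does not change. This constructs $P_1$.

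On $P([1/4,1])$ we have $\re Z_1\le K'\im Z$ for some $K'$, by the inequality above for phases at least $1/2$ and by the support property for the others. This subcategory is closed under quotients in the heart. So the last $\sigma_1$-factor of each of its objects has phase greater than a fixed $\delta>0$. The second inclusion is proved in the same way, using subobjects.
\end{proof}

\end{document}
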